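\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Unif}{\mathsf{Unif}}
\newcommand{\Ber}{\mathsf{Ber}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}

\title{A hard phase in the decoding of two-dimensional quantum codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

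\begin{document}
\maketitle

\begin{abstract}
A family of stabilizer codes subject to independent Pauli noise has two thresholds: the largest noise rate that some decoder can correct, and the largest that a polynomial-time decoder can correct. For codes whose checks are local in two dimensions, exact algorithms in special cases and numerical experiments in many others suggest that the two coincide. The known hardness results concern either worst-case syndromes or codes with dense checks.

Does geometric locality guarantee that the optimal threshold can be reached efficiently?

We prove that it does not, assuming the hardness of learning parity with noise. For any $0<p_1<p_2<0.189$ we construct two-dimensional local stabilizer codes on $n$ qubits, with distance of order $\sqrt n$, that can be decoded under uniform depolarizing noise of every rate $p\le p_2$, and on which every efficient decoder fails with probability at least $1/2-o(1)$ when $p\ge p_1$. Under the exponential form of the assumption, decoding takes time $2^{\Omega(\sqrt n/\log n)}$, so tensor network contraction has a nearly optimal exponent on typical syndromes. The same gap occurs for the toric code itself, for an open set of qubit-dependent noise models. In contrast, we show that for every local code and most noise rates, the posterior marginals of the physical errors can be approximated in linear time.
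\end{abstract}

\section{Introduction}

The threshold of a quantum code is usually defined through the maximum likelihood decoder, and its value is read off from the phase diagram of a disordered spin system \cite{DKLP02}. This is a statistical notion, which ignores the cost of decoding. A device has to run a fast decoder, and much of the work on decoders aims to bring their thresholds up to the optimal one.

For unstructured codes this is not expected to be possible. Codes intended for hardware, however, have checks that involve only a few neighboring qubits on a surface. This structure is a considerable help to algorithms, and no such code has been known to exhibit a gap.

Let us fix the setting. We write $\cP$ for the group of Pauli operators on $n$ qubits modulo phases, in additive notation. A stabilizer code is given by a list of commuting generators, and the \emph{syndrome} of an error $E\in\cP$ records which generators anticommute with $E$. The code is \emph{$\rho$-local} on the torus $(\Z/N\Z)^d$ if each site holds at most $\rho$ qubits and the support of each generator has diameter at most $\rho$. Under \emph{depolarizing noise} of rate $p$, each qubit independently suffers each of the errors $X$, $Y$, $Z$ with probability $p/3$. A \emph{decoder} receives a description of the code and of the noise, together with the syndrome of $E$. It returns $\widehat E\in\cP$, and it \emph{succeeds} if $E+\widehat E$ is a stabilizer. The maximum likelihood decoder is the one with the largest probability of success. We ask:
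\begin{center}
\emph{Can every geometrically local code be decoded efficiently up to its optimal threshold?}
\end{center}

The answer is negative already in two dimensions. A statement of this kind needs a complexity assumption, and we use learning parity with noise (LPN). Let $\adv(k,\eta,T)$ be the best advantage of a circuit of size $T$ against LPN with a $k$-bit secret, $3k$ samples and noise rate $\eta$; see Section~\ref{sec:lpn}. Let $p_{\rm H}\approx 0.1893$ be the hashing bound. It is the root in $(0,3/4)$ of $h_2(p)+p\log_2 3=1$, where $h_2$ is the binary entropy. Our codes depend on two integers $k\ge3$ and $w\ge 20$, and we set
\begin{equation}\label{eq:params}
N:=6w(4k+1),\qquad \xi:=N^2e^{-w}+2^{-k/3}.
\end{equation}

\begin{maintheorem}\label{thm:A}
Let $0<p_1<p_2<p_{\rm H}$. There are constants $\rho,C$ and $\eta\in(0,1/2)$ such that, for all $k,w$, one can sample in time polynomial in $N$ a $\rho$-local stabilizer code on $(\Z/N\Z)^2$, with four logical qubits and distance at least $N$, with the following properties.
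\begin{enumerate}[label=(\alph*)]
\item Under depolarizing noise of any rate $p\le p_2$, the maximum likelihood decoder fails with probability at most $C\xi$.
\item Under depolarizing noise of any rate $p\in[p_1,3/4]$, every decoder computed by a circuit of size $T$ succeeds with probability at most $\frac12+\adv(k,\eta,T+N^C)+C\xi$.
\end{enumerate}
The probabilities are over the code and the noise.
\end{maintheorem}

Taking $w=k$ gives $\xi\le e^{-c\sqrt N}$ for large $k$, and the LPN assumption makes the bound in (b) equal to $\frac12+o(1)$ for polynomial $T$. Our contributions are the following.
\begin{description}
\item[A hard phase under uniform noise.] In Theorem~\ref{thm:A} the optimal threshold can be arbitrarily close to the hashing bound, or above it, while the efficient threshold is arbitrarily close to zero. The distance has the largest order possible in two dimensions \cite{BT09}. To our knowledge, no such gap had been derived from a standard assumption for any quantum code with checks of bounded weight, even without a geometric constraint.

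\item[A nearly tight exponent.] For any $\rho$-local code in two dimensions with a bounded number of logical qubits, maximum likelihood decoding can be done in time $2^{O(N)}$ by summing over the stabilizers row by row. Under exponential hardness of LPN, our codes require time $2^{\Omega(N/\log N)}$ on typical syndromes (Corollary~\ref{cor:most}).

\item[A hard phase for the toric code.] The same conclusions hold for the ordinary toric code when each qubit is subject to one of five single-qubit Pauli channels (Theorem~\ref{thm:B}). The five channels may be chosen anywhere in an open set.

\item[Local marginals are easy.] For every local code, and for most values of $p$, the posterior law of the error on a typical qubit is approximately determined by the nearby syndrome (Theorem~\ref{thm:C}). A hard instance that persists over an interval of noise rates must therefore leave almost all of these marginals easy, as ours does.
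\end{description}

The idea of the construction is to let the noise build the wires of a linear circuit. In a wide strip where errors of one type are almost uniformly random, the syndrome reveals the total charge in the strip and hides its position. The strip then acts as a single parity check with long range, although all the generators of the code are local. A grid of such strips realizes an arbitrary parity check matrix.

We note two limitations. Our codes and noise patterns are not translation invariant, so we do not settle the question for the toric code under uniform depolarizing noise. Also, the decoder receives the code as an input, and any preprocessing of the code counts towards its cost.

\section{Related literature}

On the algorithmic side, Bravyi, Suchara and Vargo \cite{BSV14} gave an exact polynomial-time maximum likelihood decoder for the surface code under independent bit and phase flips; see \cite{Baz26} for faster algorithms. Tobias, Breuckmann and Placke \cite{TBP26} proposed a Markov chain decoder for problems that can be described by matchings. For general two-dimensional codes and Pauli noise, Chubb \cite{Chu21} gave an approximate tensor network decoder whose numerical thresholds are consistent with the optimal ones in all the cases he tested. A recent survey is \cite{CYDP26}. Theorem~\ref{thm:A} shows that, assuming LPN, no efficient method can have such a guarantee for all two-dimensional codes. Efficient decoders for topological codes do exist at sufficiently low noise \cite{BH13}. Accordingly, the range $\rho$ of our codes grows as $p_1\to0$.

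On the side of hardness, optimal decoding of general stabilizer codes is NP-hard \cite{HL11} and \#P-hard \cite{IP15}. The closest work to Theorem~\ref{thm:B} is that of Fischer and Miyake \cite{FM24}, who proved such results for the surface code with qubit-dependent Pauli noise. All of these theorems concern worst-case syndromes, and do not exclude an efficient decoder that succeeds with high probability. Average-case hardness is known for random stabilizer codes, through reductions from LPN \cite{PQS24,KLP25}. Those codes have checks of weight proportional to $n$.

Several ingredients of our construction have precedents. Stace, Barrett and Doherty \cite{SBD09} observed that erased qubits merge the checks of a surface code into larger ones. The use of $X$ and $Z$ strings as wires that cross, and of $Y$ errors to couple them, is in the spirit of the gadgets of \cite{FM24}. Layer codes \cite{WB24} embed an arbitrary CSS code in a three-dimensional network of surface codes. Applebaum, Ishai and Kushilevitz \cite{AIK10} obtained spatially local one-way functions from the hardness of decoding random linear codes. Our counting of error clusters follows \cite{DKLP02,KP13}.

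Finally, El Alaoui and Montanari \cite{EM19} proved that local algorithms are asymptotically optimal for estimating vertex labels on amenable graphs, at almost every level of side information. The proof of Theorem~\ref{thm:C} adapts their entropy argument, which builds on \cite{Mon08}.

\section{Background}

\subsection{Learning parity with noise}\label{sec:lpn}

Let $G\in\F^{3k\times k}$ and $s\in\F^k$ be uniform, let $z\in\F^{3k}$ have i.i.d.\ $\Ber(\eta)$ entries, and let $y\in\F^{3k}$ be uniform, all independent. We define $\adv(k,\eta,T)$ as the maximum, over randomized circuits $\mathcal D$ of size at most $T$, of
\[
\P\big(\mathcal D(G,Gs+z)=1\big)-\P\big(\mathcal D(G,y)=1\big).
\]
The \emph{LPN assumption} \cite{BFKL93} implies that $\adv(k,\eta,T)\to0$ for every fixed $\eta\in(0,1/2)$ and every $T$ polynomial in $k$. By the \emph{exponential LPN assumption} we mean that this holds with $T=2^{ck}$ for some $c=c(\eta)>0$. Our reductions use the decoder as a black box, so they also apply to quantum circuits if $\adv$ is defined with quantum circuits. We round all the probabilities that a circuit has to sample to $N$ binary digits. The resulting error is $O(\xi)$, and we do not mention it again.

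We need the standard syndrome form of the problem (see, e.g., \cite{MM11}). A proof is included in Appendix~\ref{app}.

\begin{lemma}\label{lem:syndrome}
Let $M'\in\F^{k\times 3k}$ and $y'\in\F^k$ be uniform, and let $z$ be as above, all independent. A circuit of size $T$ distinguishes $(M',M'z)$ from $(M',y')$ with advantage at most $\adv(k,\eta,T+k^{O(1)})+O(2^{-k})$.
\end{lemma}

We also use the following observation. Let $\pi$ be a law on a finite vector space over $\F$ that gives mass at least $\eta$ to every point, where $\eta<1/2$, and let $g\neq0$. Then
\begin{equation}\label{eq:deconv}
\pi \text{ is the law of } W+\zeta g, \text{ with } \zeta\sim\Ber(\eta) \text{ independent of } W.
\end{equation}
Indeed, one can take $W$ with law $[(1-\eta)\pi(\cdot)-\eta\pi(\cdot+g)]/(1-2\eta)$. This is nonnegative because all the values of $\pi$ lie in $[\eta,1-\eta]$.

\subsection{Chains on the torus}

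Let $\cE$ be the set of edges of the square lattice on $(\Z/N\Z)^2$. We write vertices as $v=(v_1,v_2)\in\{1,\dots,N\}^2$, call $v_2$ the \emph{height} of $v$, and measure distances in the $\ell_\infty$ metric of the torus. Let $A=\{0,a,b,a+b\}\cong\F^2$, and let $\alpha,\beta:A\to\F$ be the coordinates along $a$ and $b$.

A \emph{chain} is an element $K\in A^{\cE}$, and its boundary is $\partial K(v)=\sum_{e\ni v}K_e$. Note that $\sum_v\partial K(v)=0$. A \emph{cycle} is a chain with zero boundary. A \emph{horizontal cut} is the set of all edges between two consecutive heights, and vertical cuts are defined similarly. The sum of a cycle $K$ over a horizontal cut does not depend on the cut, and we denote it by $\Phi(K)$. A cycle is \emph{trivial} if its sums over horizontal and over vertical cuts vanish. In particular, a cycle whose support avoids one cut of each kind is trivial.

Two copies of the toric code place two qubits on each edge. Their Pauli operators on edge $e$ are $X_e(g)$ for $g\in A$, and $Z_e(\chi)$ for linear forms $\chi$ on $A$. An error of type $X$ is a chain and its syndrome is its boundary. It is a stabilizer exactly when it is a trivial cycle. Errors of type $Z$ are described in the same way on the dual lattice.

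\subsection{Sparse sets of edges}

Call two edges adjacent if they share a vertex or a face. Connectivity of sets of edges always refers to this relation, except when we speak of paths or open components. The vertices of a connected set $S$ of edges form a set of diameter at most $|S|$.

A random set $F\subseteq\cE$ is \emph{$\delta$-sparse} if $\P(S\subseteq F)\le\delta^{|S|}$ for every $S\subseteq \cE$. A nonempty connected set $S$ is \emph{heavy} for $F$ if $|S\cap F|\ge|S|/2$. Put $c_j:=6wj$ for $1\le j\le 4k$. We say that $S$ is \emph{close to $j$} if it has a vertex within distance $3|S|$ of $(c_j,1)$.

\begin{definition}
A set $F\subseteq\cE$ is \emph{regular} if every heavy set has fewer than $w/10$ edges, and there are at most $k/25$ indices $j$ such that some heavy set is close to $j$.
\end{definition}

\begin{lemma}\label{lem:sparse}
There is an absolute constant $\delta_0>0$ such that every $\delta_0$-sparse set is regular with probability at least $1-4\xi$.
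\end{lemma}

The proof is a counting argument, given in Appendix~\ref{app}. The constant $\delta_0$ is fixed from now on.

\section{Results for uniform depolarizing noise}

\subsection{An array of wires}

Let $m=4k$ and $r_i:=6wi$ for $1\le i\le k$. We define \emph{rows} $R_i$ and \emph{columns} $C_j$ by
\begin{align*}
R_i&:=\{v:\ 5w\le v_1\le N-5w,\ |v_2-r_i|\le w\}, &&1\le i\le k,\\
C_j&:=\{v:\ |v_1-c_j|\le\min(w,\,v_2-1,\,N-v_2)\}, &&1\le j\le m.
\end{align*}
A column is a vertical strip that narrows to a point at each of its two \emph{tips} $(c_j,1)$ and $(c_j,N)$. The tips are joined around the torus by an edge $\ell_j$, which we call the \emph{neck}. We regard $C_j$ as a planar graph that does not contain $\ell_j$. Each column is covered by the overlapping pieces
\[
C_{ij}:=\{v\in C_j:\ r_i-w\le v_2\le r_{i+1}+w\},\qquad 0\le i\le k,
\]
where the lower bound is omitted for $i=0$ and the upper bound is omitted for $i=k$. The sets $R_i$ and $C_{ij}$ are called \emph{regions}.

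Let $M\in\F^{k\times m}$ be a uniformly random matrix. Denote its first row by $u$, and the matrix of its other rows $h_1,\dots,h_{k-1}$ by $H$. Set $h_0=h_k=0$. Each region is given a \emph{type} in $A$: the rows have type $a$, and $C_{ij}$ has type
\begin{equation}\label{eq:types}
g_{ij}:=b+\big(u_j+(h_i)_j\big)a .
\end{equation}
For an edge $e$, let $B_e\subseteq A$ be the span of the types of the regions that contain both endpoints of $e$. For a vertex $v$, let $B_v$ be the span of the types of the regions that contain $v$. Thus $B_e=\{0\}$ outside the regions, and in particular on the necks. Define
\[
\cB:=\{U\in A^\cE:\ U_e\in B_e\text{ for all }e\},\qquad \Lambda x:=\sum_{j=1}^m x_j\,g_{0j}\,\ell_j\quad(x\in\F^m).
\]
For $F\subseteq\cE$, let $\cB_F$ be the set of chains in $\cB$ that vanish on $F$.

One can think of $\cB$ as the errors that occur at no cost. A unit of charge that enters column $j$ through its neck can travel along the whole column. It changes type where it meets a row, and the difference is left in that row. Conservation of charge in the rows then imposes the constraint $Hx=0$.

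\subsection{Decodability and hardness}

Our first proposition states that errors which lie in $\cB$, apart from a sparse set of edges, can be corrected.

\begin{proposition}\label{prop:decode}
Let $K$ be a random chain such that, conditionally on $M$, the set $\{e:K_e\notin B_e\}$ is $\delta_0$-sparse. There is a chain $\widehat K$, depending only on $(M,\partial K)$, such that $K+\widehat K$ is a trivial cycle with probability at least $1-6\xi$.
\end{proposition}

The second proposition applies when the noise really does contain most of $\cB$.

\begin{definition}\label{def:carry}
Consider a stabilizer code and a random error $E\in\cP$, both depending on $M$. They \emph{carry the array with parameter $\eta$} if there are a linear map $\iota:A^\cE\to\cP$ and a linear form $\lambda:\cP\to\F$ that vanishes on stabilizers, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item For every cycle $K$, the error $\iota K$ has zero syndrome and $\lambda(\iota K)=\alpha(\Phi(K))$.
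\item Given $M$, the error $E$ has the same law modulo stabilizers as
\begin{equation}\label{eq:carry}
E_0+\iota(U+\Lambda z).
\end{equation}
Here we first draw a $\delta_0$-sparse set $F$, independent of $M$. Given $(M,F)$, the variables $E_0,U,z_1,\dots,z_m$ are independent, $U$ is uniform on $\cB_F$, $z_j\sim\Ber(\eta)$ if $\ell_j\notin F$, and $z_j=0$ otherwise.
\item Circuits of size polynomial in $N$ can compute the code, $\iota$ and $\lambda$ from $M$, sample $F$, and sample $E_0$ given $(M,F)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:hard}
Suppose that a code and its noise carry the array with parameter $\eta$. A circuit of size $T$ that receives $M$ and the syndrome of $E$ outputs $\lambda(E)$ with probability at most
\[
\tfrac12+\adv\big(k,\eta,T+N^{O(1)}\big)+O(\xi).
\]
\end{proposition}

Both propositions are proved in Section~\ref{sec:proofs}. To deduce Theorem~\ref{thm:A}, we shape the noise on each edge by concatenating with an inner code of constant size.

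\begin{proof}[Proof of Theorem~\ref{thm:A}]
We use the hashing bound in the following form \cite{BDSW96,Got97}. For $p<p_{\rm H}$ and $\delta>0$, there is a stabilizer code with one logical qubit and a decoder that fails with probability at most $\delta$ under depolarizing noise of rate $p$. Fix such a code for $p=p_2$ and $\delta=\delta_0/2$, and call it the \emph{protective} code.

The \emph{repetition} code on $n_0$ qubits has generators $X_iX_{i+1}$ and logical operators $\bar X=X_1$ and $\bar Z=Z_1\cdots Z_{n_0}$. Every $X_i$ is equivalent to $\bar X$. Phase errors have probability $2p_2/3<1/2$ at rate $p_2$, and are corrected by majority vote. Choose $n_0$ so large that this vote fails with probability at most $\delta_0/2$, that
\begin{equation}\label{eq:n0}
2(1-4p_1/3)^{n_0}\le\delta_0,
\end{equation}
and that the protective code has at most $n_0$ qubits. We pad the latter to length $n_0$ with qubits in a fixed stabilizer state.

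\smallskip\noindent\emph{The code.} Start from two copies of the toric code. For each edge $e$, choose a basis $(g_1,g_2)$ of $A$ whose first $\dim B_e$ vectors span $B_e$, and let $(\chi_1,\chi_2)$ be the dual basis. The pairs $(X_e(g_s),Z_e(\chi_s))$, $s=1,2$, define two qubits. Encode the $s$-th one in a block of $n_0$ qubits, using the repetition code if $s\le\dim B_e$ and the protective code otherwise. The concatenated code is $\rho$-local with $\rho$ depending only on $n_0$, and it has four logical qubits. A nontrivial logical operator acts on at least $N$ edges, so the distance is at least $N$.

\smallskip\noindent\emph{Part (a).} A decoder can simulate additional depolarizing noise, so we may assume that $p=p_2$. First decode every block. Up to stabilizers, the remaining error is $\prod_eX_e(K_e)Z_e(K'_e)$, and its toric code syndrome is known. Given $M$, the pairs $(K_e,K'_e)$ are independent, and by the choice of the inner codes
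\[
\P\big(K_e\notin B_e\text{ or }K'_e\neq0\big)\le\delta_0 .
\]
Proposition~\ref{prop:decode} corrects $K$. To correct $K'$, choose $\widehat K'$ of smallest support with the same syndrome. The restriction of $K'+\widehat K'$ to a connected component of its support is a cycle of the dual lattice. By minimality of $\widehat K'$, each component is heavy for $\supp K'$. If $\supp K'$ is regular, all these cycles have fewer than $w/10$ edges and are trivial. By Lemma~\ref{lem:sparse}, this decoder fails with probability at most $10\xi$, and the maximum likelihood decoder does at least as well.

\smallskip\noindent\emph{Part (b).} We verify Definition~\ref{def:carry} with $\eta=(p_1/3)^{2n_0}$. Let $\iota K$ be the encoded operator $\prod_eX_e(K_e)$. Let $\lambda(E)$ record whether $E$ anticommutes with the encoded logical operator $\prod_eZ_e(\alpha)$, where the product is over a horizontal cut. This gives (i).

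Depolarizing noise can be generated by marking each qubit with probability $4p/3$, and applying a uniform Pauli operator to each marked qubit. Let $F$ be the set of edges, other than the necks, for which one of the two blocks has no marked qubit. All blocks have the same length, so $F$ is independent of $M$. It is $\delta_0$-sparse by \eqref{eq:n0}. If a repetition block contains a marked qubit $i$, then the conditional law of the error is invariant under adding $X_i$, which equals $\bar X$ modulo stabilizers. Hence adding $\iota U$, with $U$ uniform on $\cB_F$, does not change the law of the error modulo stabilizers.

On the $2n_0$ qubits of a neck, every error has probability at least $\eta$. By \eqref{eq:deconv}, the error there is the sum of $z_j\,\iota(g_{0j}\ell_j)$, with $z_j\sim\Ber(\eta)$, and an independent term. Let $E_0$ consist of these independent terms and of the errors on all other edges. This proves (ii), and (iii) is clear.

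A decoder that succeeds has $\lambda(\widehat E)=\lambda(E)$, so (b) follows from Proposition~\ref{prop:hard}.
\end{proof}

Part (b) is stated on average over the code, but it implies hardness for almost all codes in the ensemble.

\begin{corollary}\label{cor:most}
In Theorem~\ref{thm:A}, let $k\to\infty$ with $\lceil 3\log k\rceil\le w\le k$. Fix $p\in[p_1,p_2]$ and $\eps>0$. Under the LPN assumption, for every sequence of decoders of polynomial size, the following holds with probability tending to one over the code: the maximum likelihood decoder succeeds with probability at least $1-\eps$, and the given decoder succeeds with probability at most $\frac12+\eps$.

Under the exponential LPN assumption, and for $w=\lceil3\log k\rceil$, the same holds for decoders of size $2^{cN/\log N}$, for some $c>0$.
\end{corollary}

\begin{proof}
We have $\xi\to0$, so the first assertion follows from (a) and Markov's inequality. For the given decoder, let $s(M):=\P(\lambda(\widehat E)=\lambda(E)\mid M)$, which is at least its success probability. Consider the circuit that first estimates $s(M)$ from $N$ simulated errors. It outputs $\lambda(\widehat E)$ if the estimate exceeds $\frac12+\frac\eps2$, and a fair bit otherwise. By Hoeffding's inequality, this circuit outputs $\lambda(E)$ with probability at least
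\[
\tfrac12+\eps\,\P\big(s(M)\ge\tfrac12+\eps\big)-o(1).
\]
Proposition~\ref{prop:hard} shows that $\P(s(M)\ge\frac12+\eps)\to0$. For the last assertion, note that $k=\Theta(N/\log N)$ when $w=\lceil3\log k\rceil$.
\end{proof}

\section{Results for the toric code}

We now fix the code and let the noise depend on the qubit. Identify $A$ with the single-qubit Pauli group modulo phases, through $a=X$ and $b=Z$. This group has five subgroups.

\begin{maintheorem}\label{thm:B}
There is an absolute constant $\delta_1>0$ with the following property. For each subgroup $B\subseteq A$, let $\pi_B$ be a law on $A$ with $\dTV(\pi_B,\Unif(B))\le\delta_1$, and suppose that $\eta:=\min_{B,g}\pi_B(g)>0$. For all $k,w$, one can sample in time polynomial in $N$ an assignment $q\mapsto B_q$ of subgroups to the qubits of the toric code of side $4N$, such that the following holds when the errors $E_q\sim\pi_{B_q}$ are independent.
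\begin{enumerate}[label=(\alph*)]
\item The maximum likelihood decoder fails with probability $O(\xi)$.
\item Every decoder computed by a circuit of size $T$ succeeds with probability at most $\frac12+\adv(k,\eta,T+N^{O(1)})+O(\xi)$.
\end{enumerate}
\end{maintheorem}

\begin{proof}
We call the lattice of side $4N$ \emph{fine}, and the lattice of side $N$ \emph{coarse}. The qubits are the fine edges. Errors of type $X$ are chains on the fine lattice with coefficients in $\F$, and errors of type $Z$ are such chains on its dual. We label a fine face by its lower left corner.

\smallskip\noindent\emph{Drawing the coarse lattice twice.} To the coarse edge $e$ from $(0,0)$ to $(1,0)$ we associate the straight fine path $P_e$ from $(0,0)$ to $(4,0)$, and the dual path $P'_e$ through the faces
\[
(0,0),\ (1,0),\ (1,-1),\ (2,-1),\ (2,0),\ (3,0),\ (4,0).
\]
The qubit between the vertices $(1,0)$ and $(2,0)$ belongs to both paths, and we call it the \emph{link} of $e$. The paths and links of the other coarse edges are obtained by exchanging the two coordinates and by translating by $4\Z^2$.

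The five interior faces listed above and their five mirror images are distinct and nonzero modulo $4$. So the paths $P'_e$, like the paths $P_e$, are disjoint except at their endpoints, and form a subdivision of the coarse lattice. Define the linear map $\iota$ by letting $\iota(a\,e)$ be $X$ on $P_e$, and $\iota(b\,e)$ be $Z$ on $P'_e$.

If $q$ is the link of $e$, set $B_q=B_e$. Otherwise let $B_q$ be generated by $X$ if $q$ lies on some $P_e$, together with $Z$ if $q$ lies on some $P'_e$.

We will use the following fact twice. Suppose that an edge can belong to a random set only if one of at most $c$ associated events occurs. Suppose that these events are independent, have probability at most $\delta$ with $c\delta\le1$, and are each associated with at most $c$ edges. Then the set is $(c\delta)^{1/c^2}$-sparse. Indeed, any set $S$ contains $|S|/c^2$ or more edges with disjoint families of events.

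\smallskip\noindent\emph{Part (a).} Removing the links from $\bigcup_eP_e$ leaves one tree of bounded size around each coarse vertex. Map each fine vertex to a coarse vertex at bounded distance, so that each tree is sent to its own coarse vertex. Then map each fine edge to a shortest coarse path between the images of its endpoints. Apply this map to the $X$ part of an error, with coefficient $a$. Do the same on the dual lattice, using the paths $P'_e$, for the $Z$ part and with coefficient $b$.

We obtain a linear map $\Pi:\cP\to A^\cE$ such that $\Pi\iota$ is the identity and $\partial\Pi E$ is a function of the syndrome of $E$. Since $\Pi$ moves edges by a bounded distance, it preserves winding numbers. So an error with zero syndrome is a stabilizer if and only if its image is a trivial cycle.

An error in $B_q$ on qubit $q$ is mapped into $\cB$: its image is zero unless $q$ is the link of some $e$, in which case the image lies in $B_e\,e$. Also $\P(E_q\notin B_q)\le\delta_1$. By the fact above, $\{e:(\Pi E)_e\notin B_e\}$ is $\delta_0$-sparse if $\delta_1$ is small enough.

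Let $\widehat K$ be given by Proposition~\ref{prop:decode} for $K=\Pi E$. Choose any $E'$ with the observed syndrome, and output $\widehat E=E'+\iota(\widehat K+\Pi E')$. When $K+\widehat K$ is a trivial cycle, $E+\widehat E$ has zero syndrome and $\Pi(E+\widehat E)=K+\widehat K$. Hence the decoder succeeds.

\smallskip\noindent\emph{Part (b).} We verify Definition~\ref{def:carry}. Let $\lambda(E)$ be the parity of the $X$ part of $E$ on a fine horizontal cut. Property (i) holds.

We have $\pi_B\ge(1-4\delta_1)\Unif(B)$ for every $B$. So we can generate the noise by first marking each qubit with probability $1-4\delta_1$, and giving each marked qubit $q$ a uniform error in $B_q$. We do this for all qubits except the links of the necks. Let $F$ be the set of coarse edges $e$ such that $P_e\cup P'_e$ contains an unmarked qubit other than the link of a neck. This set is independent of $M$, and is $\delta_0$-sparse if $\delta_1$ is small enough. Given the marks, the law of the error is invariant under $\iota\cB_F$.

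By \eqref{eq:deconv}, the error on the link of $\ell_j$ contains an independent term $z_jg_{0j}$ with $z_j\sim\Ber(\eta)$. Suppose that $\ell_j\notin F$. Then $\iota(g_{0j}\ell_j)$ differs from the operator $g_{0j}$ on the link by elements of $B_q$ on marked qubits $q$. We may therefore replace this term by $z_j\,\iota(g_{0j}\ell_j)$ without changing the law of the error. Collecting everything else in $E_0$ proves (ii), and (iii) is clear. Proposition~\ref{prop:hard} completes the proof.
\end{proof}

\section{Results for local marginals}

The LPN noise in our construction occupies $4k$ of the $2N^2$ edges. The next theorem shows that, for most noise rates, no local code can have hard marginals on a positive fraction of its qubits.

Consider a $\rho$-local code with $n$ qubits on $(\Z/N\Z)^d$, under depolarizing noise of rate $p$, and let $\sigma$ be the syndrome. For a set $S$ of qubits, let $\sigma_S$ be the part of $\sigma$ given by the generators supported in $S$. Let $\partial S$ be the set of qubits of $S$ on which some other generator acts. For $l\le N$, partition the torus into boxes of side at most $l$ in such a way that the corresponding sets $S$ of qubits satisfy $\sum_S|\partial S|\le C(d,\rho)\,n/l$. A suitable translate of a grid has this property. For a qubit $q\in S$, put
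\[
\mu_q:=\P(E_q\in\cdot\mid\sigma),\qquad \widehat\mu_q:=\P(E_q\in\cdot\mid\sigma_S).
\]
For fixed $l$, all the $\widehat\mu_q$ can be computed in time $O(n)$.

\begin{maintheorem}\label{thm:C}
There is a constant $C=C(d,\rho)$ such that
\[
\int_0^{1/2}\frac1n\sum_q\E\big[\dTV(\mu_q,\widehat\mu_q)\big]\,\mathrm dp\le\frac{C}{\sqrt l}.
\]
\end{maintheorem}

\begin{proof}
Fix $S$, and let $\mu^+_q:=\P(E_q\in\cdot\mid\sigma_S,E_{\partial S})$ for $q\in S$. Conditioning also on $E_{S^c}$ does not change $\mu_q^+$, and determines $\sigma$. Hence $\mu_q=\E[\mu^+_q\mid\sigma]$. By convexity, $\E\,\dTV(\mu_q,\widehat\mu_q)\le\E\,\dTV(\mu^+_q,\widehat\mu_q)$.

Let $V$ be uniform among the errors on $S$ that commute with all generators supported in $S$, and let $W=V+E_S$. Given $\sigma_S$, the vector $W$ is independent of $E$. Therefore $\widehat\mu_q$ and $\mu_q^+$ are the translates by $W_q$ of the laws of $V_q$ given $W$ and given $(W,V_{\partial S})$, respectively.

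Write $1-4p/3=e^{-t}$. Increasing $t$ by $h$ amounts to resampling each coordinate of $W$ uniformly with probability $1-e^{-h}$. Disclosing which coordinates were resampled can only increase the information about $V_{\partial S}$. Letting $h\to0$, we get
\[
\frac{\mathrm d}{\mathrm dt}I(V_{\partial S};W)\le-\sum_{q\in S}I_q,\qquad I_q:=I(V_{\partial S};W_q\mid W_{S\setminus q}).
\]
Since $0\le I(V_{\partial S};W)\le|\partial S|\log4$, it follows that
\begin{equation}\label{eq:budget}
\int_0^\infty\sum_{q\in S}I_q\,\mathrm dt\le|\partial S|\log 4 .
\end{equation}

Let $\nu$ and $\nu^+$ be the laws of $V_q$ given $W_{S\setminus q}$ and given $(W_{S\setminus q},V_{\partial S})$. The corresponding laws of $W_q$ differ by $e^{-t}(\nu^+-\nu)$. Pinsker's inequality gives $\E\,\dTV(\nu,\nu^+)\le e^t\sqrt{I_q/2}$. Updating both laws by the observation $W_q$ at most doubles their expected distance, by the triangle inequality for the two joint laws of $(V_q,W_q)$. Hence
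\[
\E\,\dTV(\mu_q,\widehat\mu_q)\le 2e^t\sqrt{I_q/2}.
\]
We have $t\le\log3$ for $p\le1/2$. The claim follows by summing over $q$ and $S$, and applying the Cauchy--Schwarz inequality and \eqref{eq:budget}.
\end{proof}

\section{Proofs of Propositions~\ref{prop:decode} and~\ref{prop:hard}}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:decode}}

We first check that the array enforces the parity checks $H$.

\begin{lemma}\label{lem:checks}
Let $x\in\F^m$ and $U\in\cB$, and suppose that $K=\Lambda x+U$ is a cycle. Then $Hx=0$ and $\alpha(\Phi(K))=\langle u,x\rangle$. If $x=0$, then $K$ is trivial.
\end{lemma}

\begin{proof}
The horizontal cut between heights $N$ and $1$ meets the support of $K$ only in the necks. So $\Phi(K)=\sum_jx_jg_{0j}$, whose $a$-coordinate is $\langle u,x\rangle$. The support also avoids the vertical cut between $v_1=N$ and $v_1=1$. This proves the last two assertions.

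The cycle $\beta(K)$ is supported on the vertex-disjoint graphs $C_j\cup\{\ell_j\}$, because the rows have type $a$. Its restriction to the $j$-th graph is therefore a cycle, with sum $x_j$ over every horizontal cut. For $1\le i\le k-1$, the only regions that meet the cut just above height $r_i+3w$ are the $C_{ij}$. Hence $\Phi(K)=\sum_jx_jg_{ij}$. Comparing the two expressions for $\Phi(K)$ and using \eqref{eq:types} gives $\langle h_i,x\rangle=0$.
\end{proof}

Next we show that a small error which leaves charges only in the regions is harmless, unless it crosses a neck. Let $\mathcal Z_0$ denote the space of trivial cycles.

\begin{lemma}\label{lem:local}
Let $D$ be a chain supported on a connected set $S$ with $|S|<w/10$, and suppose that $\partial D(v)\in B_v$ for all $v$. Then either $D\in\cB+\mathcal Z_0$, or there is an index $j$ such that $S$ is close to $j$ and $D\in g_{0j}\ell_j+\cB+\mathcal Z_0$.
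\end{lemma}

\begin{proof}
Write each $\partial D(v)$ as a sum of types of regions containing $v$. We call each term a \emph{charge}, and remember its vertex and its region. The types of all the charges sum to zero.

If $S$ meets no region, then $D$ is a cycle of small diameter and is trivial. Otherwise, the regions that meet $S$ are at distance less than $w/10$ from each other. By the spacing of the regions, there are two cases.

In the first case they all belong to a triple $\{R_i,C_{i-1,j},C_{ij}\}$. Join each charge to the vertex $(c_j,r_i)$ by a path in its own region, weighted by its type. The sum $U$ of these paths lies in $\cB$, and $D+U$ is a cycle. It avoids the vertical cut between $v_1=N$ and $v_1=1$. It avoids the horizontal cut just above height $3w$ if $i\ge2$, and the one just above height $r_k+3w$ if $i=1$. So $D+U$ is trivial.

In the second case the regions are $C_{0j}$ and $C_{kj}$, which have the same type $g_{0j}$. Then $S$ has a vertex of $C_{0j}$ of height at most $|S|$. This vertex is within distance $|S|$ of $(c_j,1)$, so $S$ is close to $j$. The numbers of charges in the two regions have the same parity $t$. Join each charge to the tip in its own region, and let $U\in\cB$ be the sum of these weighted paths. Then $D+U+t\,g_{0j}\ell_j$ is a cycle. It avoids the same vertical cut as before and the horizontal cut just above height $9w$, so it is trivial.
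\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decode}]
Let $F=\{e:K_e\notin B_e\}$, and let $K^F$ be the restriction of $K$ to $F$. Thus $K+K^F\in\cB$. We assume that $F$ is regular, and that $\ker H$ has no nonzero vector of weight at most $2k/25$. The first condition fails with probability at most $4\xi$ by Lemma~\ref{lem:sparse}. The second fails with probability at most $2^{4kh_2(1/50)}2^{-(k-1)}\le2\cdot2^{-k/3}$, by a union bound. The decoder has two stages.

\smallskip\noindent\emph{Stage one.} Choose a chain $L$ of smallest support such that
\begin{equation}\label{eq:stage1}
\partial L(v)+\partial K(v)\in B_v\qquad\text{for all }v.
\end{equation}
The chain $K^F$ satisfies \eqref{eq:stage1}. Let $D=K^F+L$, let $S$ be a connected component of $\supp D$, and let $D^S$ be the restriction of $D$ to $S$. Different components share no vertex, so $\partial D^S(v)\in B_v$ for all $v$. Therefore $L+D^S$ also satisfies \eqref{eq:stage1}, and it equals $K^F$ on $S$. By minimality of $L$, we get $|S\cap\supp L|\le|S\cap F|$. Since $S\subseteq F\cup\supp L$, the set $S$ is heavy for $F$.

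As $F$ is regular, Lemma~\ref{lem:local} applies to every component, and at most $k/25$ indices $j$ arise in its second alternative. Summing over the components, we find $x\in\F^m$ of weight at most $k/25$ such that
\begin{equation}\label{eq:residual}
K+L\in\Lambda x+\cB+\mathcal Z_0 .
\end{equation}

\smallskip\noindent\emph{Stage two.} By exhaustive search, find $\widehat x$ of weight at most $k/25$ and $\widehat U\in\cB$ such that $\widehat K:=L+\Lambda\widehat x+\widehat U$ has boundary $\partial K$. Such a pair exists by \eqref{eq:residual}. Then $K+\widehat K$ is a cycle, and it differs by a trivial cycle from an element of $\Lambda(x+\widehat x)+\cB$. Lemma~\ref{lem:checks} gives $H(x+\widehat x)=0$, hence $\widehat x=x$. The same lemma now shows that $K+\widehat K$ is trivial.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hard}}

Call the edges of $F$ \emph{closed} and the other edges \emph{open}. Column $j$ is \emph{good} if $\ell_j$ is open and the two tips are joined by an open path in $C_j$. This depends only on $F$ and can be tested in polynomial time. The main step is a converse to Lemma~\ref{lem:checks} that uses only open edges.

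\begin{lemma}\label{lem:lift}
Suppose that $F$ is regular. Then at least $3k$ columns are good. Moreover, for every $x\in\ker H$ supported on good columns, there is $U_x\in\cB_F$ such that $\Lambda x+U_x$ is a cycle.
\end{lemma}

\begin{proof}
A minimal edge cut in a connected plane graph is dual to a simple cycle, which visits the outer face at most once. The bounded faces of $C_j$ and $R_i$ are unit squares. So a minimal cut in either graph is a connected set of edges. If all its edges are closed then it is heavy, and has fewer than $w/10$ edges.

\smallskip\noindent\emph{Most columns are good.} Suppose that column $j$ is not good. We claim that some heavy set is close to $j$. If $\ell_j$ is closed, then $\{\ell_j\}$ is such a set. Otherwise a minimal cut $S$ of closed edges separates the two tips in $C_j$. It meets the central line $v_1=c_j$. It also meets the path between the tips along the right side of $C_j$, whose vertices satisfy
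\[
v_1-c_j\ge\min(w,v_2-1,N-v_2)-1 .
\]
Hence $S$ has a vertex with $|v_1-c_j|\le|S|$ and $\min(w,v_2-1,N-v_2)\le|S|+1<w$. This vertex is within distance $|S|+2\le3|S|$ of $(c_j,1)$, which proves the claim. By regularity, at least $4k-k/25\ge3k$ columns are good.

\smallskip\noindent\emph{Each row has at most one tall component.} Call a component of the open subgraph of $R_i$ \emph{tall} if it meets at least $w$ horizontal lines. Suppose that there are two tall components. A minimal cut of closed edges separates them, and splits $R_i$ into two parts. If each part contains a whole horizontal line of $R_i$, then every vertical line of $R_i$ contains an edge of the cut. Otherwise one of the parts contains no whole horizontal line, and then each horizontal line that meets it contains an edge of the cut. In both cases the cut has at least $w$ edges, a contradiction.

\smallskip\noindent\emph{Construction of the cycle.} For a good column $j$, let $\gamma_j$ be a self-avoiding open path in $C_j$ from $(c_j,1)$ to $(c_j,N)$. For an edge $e$ of $\gamma_j$, let $i(e)$ be the least $i\in\{0,\dots,k\}$ such that both endpoints of $e$ have height at most $r_{i+1}$, where $r_{k+1}:=N$. Then $e$ lies in $C_{i(e),j}$. Define
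\[
K_j:=g_{0j}\ell_j+\sum_{e\in\gamma_j}g_{i(e),j}\,e\ \in\ g_{0j}\ell_j+\cB_F .
\]
Since $g_{kj}=g_{0j}$, the boundary of $K_j$ vanishes at both tips. Elsewhere it can be nonzero only where $i(e)$ changes along $\gamma_j$. A change between $i-1$ and $i$ takes place at a vertex of height $r_i$, and contributes
\[
g_{i-1,j}+g_{ij}=(h_{i-1}+h_i)_j\,a .
\]
There is an odd number of such changes for each $1\le i\le k$. Each of these vertices belongs to the tall component of $R_i$, because $\gamma_j$ continues from it until it reaches height $r_i\pm w$.

It follows that the boundary of $\sum_jx_jK_j$ takes values in $\{0,a\}$ and is supported on the tall components of the rows. Its sum over $R_i$ is $\langle h_{i-1}+h_i,x\rangle\,a=0$. We can therefore pair up its nonzero vertices in each $R_i$, and join the pairs by open paths in $R_i$ weighted by $a$. These paths belong to $\cB_F$. Adding them to $\sum_jx_jK_j$ gives the required cycle.
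\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Let $\mathcal D$ be a circuit of size $T$ that outputs $\lambda(E)$ with probability $\theta$. We build a distinguisher for Lemma~\ref{lem:syndrome}. Its input is a matrix $M'\in\F^{k\times3k}$ and a vector $y=(y_0,y_*)\in\F\times\F^{k-1}$. It proceeds as follows.
\begin{enumerate}
\item Sample $F$. If fewer than $3k$ columns are good, output a fair bit. Otherwise let $J$ be the set of the first $3k$ good columns.
\item Form $M$ by placing the columns of $M'$ in the positions $J$ and independent uniform columns elsewhere. This defines $u$, $H$ and the code.
\item Find $\tilde z\in\F^m$, supported on $J$, such that $H\tilde z=y_*$. If there is no solution, output a fair bit.
\item Sample $E_0$, $U$ and $(z_j)_{j\notin J}$ as in \eqref{eq:carry}. Let $z^{\rm out}\in\F^m$ have these entries outside $J$ and vanish on $J$. Set
\[
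\tilde E:=E_0+\iota\big(U+\Lambda z^{\rm out}+\Lambda\tilde z\big).
\]
\item Run $\mathcal D$ on $M$ and the syndrome of $\tilde E$. Output $1$ if and only if its answer equals $\lambda(\tilde E)+\langle u,\tilde z\rangle+y_0$.
\end{enumerate}
This is a circuit of size $T+N^{O(1)}$. If $y$ is uniform and independent of $M'$, then $y_0$ is a fair bit that is used only in the last comparison. The output is then $1$ with probability exactly $1/2$.

Now suppose that $y=M'z'$, where $z'$ has i.i.d.\ $\Ber(\eta)$ entries. Regard $z'$ as a vector in $\F^m$ supported on $J$, so that $y_0=\langle u,z'\rangle$ and $y_*=Hz'$. Condition on a regular set $F$. Steps 1 and 3 do not stop the procedure, and $M$ is uniform. The vector $x:=z'+\tilde z$ lies in $\ker H$ and is supported on good columns. With $U_x$ as in Lemma~\ref{lem:lift}, define
\[
E:=\tilde E+\iota(\Lambda x+U_x)=E_0+\iota\big((U+U_x)+\Lambda(z^{\rm out}+z')\big).
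\]
Given all the other variables, $U+U_x$ is uniform on $\cB_F$. Hence $(M,E)$ has exactly the law prescribed by \eqref{eq:carry}, conditionally on $F$. Since $\Lambda x+U_x$ is a cycle, Definition~\ref{def:carry}(i) and Lemma~\ref{lem:checks} show that $E$ and $\tilde E$ have the same syndrome, and that
\[
\lambda(E)=\lambda(\tilde E)+\langle u,x\rangle=\lambda(\tilde E)+\langle u,\tilde z\rangle+y_0 .
\]
So the distinguisher outputs $1$ exactly when $\mathcal D$ returns $\lambda(E)$. By Lemma~\ref{lem:sparse}, this has probability at least $\theta-4\xi$ overall. The advantage is therefore at least $\theta-\frac12-4\xi$, and the proposition follows from Lemma~\ref{lem:syndrome}.
\end{proof}

\appendix

\section{Proofs of the auxiliary lemmas}\label{app}

\subsection{Proof of Lemma~\ref{lem:syndrome}}

Given an input $(G,y)$, let $M'$ have $k$ independent rows, each uniform in the space $\{h\in\F^{3k}:h^\top G=0\}$, and pass $(M',M'y)$ to the distinguisher. This space has dimension at least $2k$, so $M'$ has rank $k$ with probability at least $1-2^{-k}$. The law of $M'$ is invariant under right multiplication by invertible matrices, and these act transitively on the matrices of rank $k$. Hence $M'$ is within total variation distance $O(2^{-k})$ of a uniform matrix. If $y=Gs+z$, then $M'y=M'z$, and $z$ is independent of $M'$. If $y$ is uniform, then $M'y$ is uniform conditionally on any $M'$ of rank $k$. The lemma follows. \qed

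\subsection{Proof of Lemma~\ref{lem:sparse}}

Each edge is adjacent to $8$ others. The number of connected sets of $s$ edges that contain a given edge is therefore at most $(8e)^s\le22^s$. Let $F$ be $\delta$-sparse, and let $S_1,\dots,S_t$ be disjoint connected sets. Summing over the possible intersections with $F$ gives
\begin{equation}\label{eq:heavy}
\P(S_1,\dots,S_t\text{ are all heavy})\le\prod_{i=1}^t(2\sqrt\delta)^{|S_i|}.
\end{equation}
If $44\sqrt\delta\le e^{-10}$, a heavy set with at least $w/10$ edges exists with probability at most
\[
2N^2\sum_{s\ge w/10}(44\sqrt\delta)^s\le4N^2e^{-w}.
\]

A connected set that is close to $j$ and has fewer than $w/10$ edges lies within distance $w$ of $(c_j,1)$. Such sets are therefore disjoint for different $j$. The number of connected sets of $s$ edges that are close to $j$ is at most $4(6s+1)^2\,22^s$. Put
\[
\vartheta:=\sum_{s\ge1}4(6s+1)^2(44\sqrt\delta)^s ,
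\]
and choose $\delta=\delta_0$ so small that also $\vartheta\le2^{-125}$. By \eqref{eq:heavy}, the probability that more than $k/25$ indices $j$ have a heavy set of fewer than $w/10$ edges close to them is at most $2^{4k}\vartheta^{k/25}\le2^{-k}$. The two bounds add up to at most $4\xi$. \qed

\end{document}
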